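# Uniform Play Is Optimal: The Approximation Threshold for Nash Equilibria in k-Action Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a game with $k$ actions per player and payoffs in $[0,1]$, uniform play is a $(1-1/k)$-Nash equilibrium. We show that this guarantee is optimal for every $k$, even if only the players' *average* regret must be small. For every constant $\varepsilon<1-1/k$, finding an $\varepsilon$-Nash equilibrium is PPAD-hard in succinct games and requires $2^{\Omega(N)}$ randomized payoff queries in $N$-player games. These two results are unconditional. Given the PCP theorem for PPAD, whose proof was recently announced, the problem is PPAD-complete in graphical games of constant degree. This determines the threshold asked for by Deligkas, Fearnley, Hollender and Melissourgos, who conjectured that it is $1/2$.

## 1. Introduction

All payoffs lie in $[0,1]$. A game is *win-lose* if they lie in $\{0,1\}$. The *regret* of player $i$ at a mixed profile $x$ is
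$$\max_a u_i(a,x_{-i})-u_i(x).$$
The profile is an *$\varepsilon$-Nash equilibrium* ($\varepsilon$-NE) if every regret is at most $\varepsilon$. Its *average regret* is the mean of the players' regrets.

A *graphical game* of degree $d$ is given by a graph of maximum degree $d$ on the players and by explicit payoff tables. Each payoff depends only on the actions of the player and her neighbours. A *succinct game* is given by a Boolean circuit that computes the payoffs.

A player who mixes uniformly over $k$ actions has regret at most $1-1/k$. Can an efficient algorithm guarantee anything better? The first open question of [DFHM24] reads: "What is the intractability threshold for ε-NE in graphical games with more than two actions?"

### 1.1 Best previous results

**Graphical games.** Rubinstein [Rub18] proved PPAD-hardness for a small constant $\varepsilon$. Deligkas, Fearnley, Hollender and Melissourgos [DFHM24] proved it for every $\varepsilon<1/2$, which is tight for $k=2$. They conjectured that a $1/2$-NE can be found in polynomial time for any number of actions. For polymatrix games, every constant above $1/2$ is achievable [DFSS17].

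**Unboundedly many actions.** Deng, Li, Wang and Zhang [DLWZ26] proved a quasipolynomial lower bound for every $\varepsilon<1$, also for average regret, assuming the Exponential Time Hypothesis for PPAD. Under that hypothesis this refutes the conjecture. Their games have constantly many players and a growing number of actions, so they give no bound for any fixed $k$. They can also be solved in quasipolynomial time [LMM03], so they are not expected to be PPAD-hard.

**Succinct games and queries.** Following [Bab16, CCT17], Rubinstein [Rub16] proved PPAD-hardness for succinct games and a $2^{\Omega(N)}$ randomized query bound. Both hold for a small constant $\varepsilon$, even if a small constant fraction of the players is exempt. For *deterministic* algorithms, Goldberg and Katzman [GK21] proved an exponential query bound for $\varepsilon<1-1/k$.

To my knowledge, no PPAD-hardness and no exponential randomized query bound was known for $\varepsilon$-NE with any $\varepsilon\ge 1/2$.

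### 1.2 New results

The problem $\delta$-Pure-Circuit, defined in Section 5.1, asks for an assignment satisfying all but a $\delta$ fraction of the gates of a cyclic circuit. *PCP for PPAD* is the statement that this problem is PPAD-hard for some $\delta>0$. It is implied by the conjecture of [BPR16]; this formulation is from [DFHM26]. OpenAI has announced a proof of that conjecture [OAI26].

**Theorem 1 (graphical games).** Fix $k\ge2$ and $0<\varepsilon<1-1/k$.

(a) For every $\delta>0$ there is a constant $d$ such that $\delta$-Pure-Circuit reduces in polynomial time to finding a profile of average regret at most $\varepsilon$ in a $k$-action win-lose graphical game of degree $d$.

(b) Hence, given PCP for PPAD, this problem and the problem of finding an $\varepsilon$-NE in such games are PPAD-complete for some constant $d$.

**Theorem 2 (succinct games and queries).** Fix $k\ge2$ and $0<\varepsilon<1-1/k$. Consider finding a profile of average regret at most $\varepsilon$ in a $k$-action win-lose game.

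(a) The problem is PPAD-hard for succinct games.

(b) For infinitely many $N$, every randomized algorithm that solves it on $N$-player games with probability at least $2/3$ makes $2^{\Omega(N)}$ payoff queries. A query returns all payoffs at one pure profile.

In particular, both bounds hold for finding an $\varepsilon$-NE.

**Corollary 3 (satisfying a fraction of the players).** Fix $k\ge2$.

(a) Let $\varepsilon\in(0,1)$ and $\alpha\in(0,1]$ satisfy $\alpha(1-\varepsilon)>1/k$. The lower bounds of Theorems 1 and 2 hold for finding a profile in which at least an $\alpha$ fraction of the players have regret at most $\varepsilon$.

(b) At each boundary point $(\alpha,\varepsilon)=(t/k,\,1-1/t)$, $t=1,\dots,k$, such a profile can be found in polynomial time in bounded-degree graphical games.

Only Theorem 1(b) and its counterpart in Corollary 3(a) rely on PCP for PPAD. I use that statement as a black box and have not checked the announced proof. Proposition 9 shows that, for average regret, this dependence cannot be avoided.

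### 1.3 The idea and its sources

When $\varepsilon\ge1/2$, a player may put as much probability on a decoy as on her best response. Majority decoding, which underlies the bound of [DFHM24], then fails.

Our construction has a parallel in Liu's endpoint-tight hardness for pacing and throttling [Liu26]. Liu spreads a signal over $K$ levels, with $K$ chosen after the approximation parameter. In the *blocker amplifier*, the signal must pass all $K$ levels, so a constant factor per level compounds until it overcomes any fixed slack. In the *geometric wire*, the total leakage is that of a constant number of levels.

We use $K$ levels to handle decoys. Players are asked to transmit a message with $K$ levels. Level $j$ of the correct message encodes $f(z_j)$, where $f$ is a hard Brouwer function. The point $z_j$ is the average level-$j$ content of those transmitted messages that are correct on all earlier levels. If $z_j$ is far from $f(z_j)$, then level $j$ blocks a constant fraction of the surviving weight. Low regret forces a fixed amount of weight through all levels, so some $z_j$ is an approximate fixed point.

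A closely related multi-round filter is the main tool of [DLWZ26]. There, one action names a whole sequence of action profiles, and all players share one global filter. We need two further ingredients.

- **Exactly $k$ actions.** Each player reports one $k$-ary hash of the message, and we weight messages by their *squared* advantage over uniform play. This follows the Fourier decoding of long codes [Hås01] and gives the sharp constant $1-1/k$.
- **Bounded degree.** Each coordinate has its own local filter, and the filters are coupled by an expander. All error estimates are independent of the dimension.

We also use shifted rounding grids, as in [DGP09, CDT09], and replicated players, as in [CCT17, DFHM24].

## 2. The amplification theorem

For $z\in\mathbb R^n$ write $\|z\|=\frac1n\sum_v|z(v)|$. Call $f:[0,1]^n\to[0,1]^n$ *$\Lambda$-regular* if
$$\|f(z)-f(z')\|\le\Lambda\,\|z-z'\|^{1/2}\qquad\text{for all }z,z'.$$
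Call a map *$q$-local* if each output coordinate depends on at most $q$ inputs and each input affects at most $q$ outputs.

**Theorem 4.** For all $k\ge2$, $0<\varepsilon<1-1/k$, $\gamma\in(0,1)$ and $\Lambda\ge1$, there is an integer $Q$ with the following property. Let $f$ be $\Lambda$-regular. Let $\tilde f:[0,1]^n\to[0,1]^n$ be any map that is everywhere within $1/Q$ of $f$ in each coordinate. Then there is a $k$-action win-lose game with between $n$ and $Qn$ players such that:

1. From any profile of average regret at most $\varepsilon$, one can compute $z$ with $\|f(z)-z\|\le\gamma$, in polynomial time and with at most $Q$ evaluations of $\tilde f$.
2. All payoffs at a pure profile can be computed in polynomial time with at most $Q$ evaluations of $\tilde f$.
3. If $\tilde f$ is $q$-local, the game is graphical, with degree bounded in terms of $k,\varepsilon,\gamma,\Lambda,q$.

The map $\tilde f$ only serves to allow finite-precision evaluation of $f$.

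We use a standard fact about expanders. For every $\lambda>0$ there is a $D$ such that, for every $n$, one can construct in time $\mathrm{poly}(n)$ a rational, symmetric, stochastic $n\times n$ matrix $P$ with at most $D$ nonzero entries per row and
$$\operatorname{Var}(P\mu)\le\lambda^2\operatorname{Var}(\mu)\qquad\text{for all }\mu\in\mathbb R^n. \tag{1}$$
The variance is over a uniformly random coordinate. One can take a power of the lazy random walk on an explicit constant-degree expander; see [Din07, Section 2].

## 3. The construction

### 3.1 Constants

Increasing $\varepsilon$ slightly, we may assume it is rational. Set
$$\eta=1-\frac1k-\varepsilon,\qquad \tau=\frac{\eta^2}{8},\qquad R=\Big\lceil\frac4\gamma\Big\rceil,\qquad K=\Big\lceil\frac{4\ln(1/\tau)}{\gamma}\Big\rceil .$$
Choose $\lambda>0$ with $\lambda^2\le\gamma\tau^2/4$, and take $D$ and $P$ as in (1). Put
$$C=2+6D+2DR\Lambda/\sqrt\tau .$$
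Finally, choose an integer $S\ge2$ with
$$C^2\,(4/S)^{2^{-K}}\le\eta/4, \tag{2}$$
and let $M=S^2$. None of these constants depends on $n$. We will take $Q\ge RS$, so that $\tilde f$ has error at most $1/(RS)$.

### 3.2 Blocks, messages and players

For $b\in[n]$, *block* $b$ is the set $I_b=\{v:P_{bv}>0\}$, listed in increasing order. Each block has at most $D$ elements. Since $P$ is symmetric, each coordinate lies in at most $D$ blocks.

A *message* is a tuple $g=(g_1,\dots,g_K)$ whose *levels* $g_j$ belong to $\{0,\dots,R\}^D$. For $v\in I_b$, let $g_j[b,v]$ be the entry of $g_j$ at the position that $v$ occupies in $I_b$. Let $\mathcal M$ be the set of messages and $\mathcal H$ the set of all functions $h:\mathcal M\to[k]$. Both sets have constant size.

There is one player, with action set $[k]$, for each tuple
$$(b,s,h,c)\in[n]\times\{0,\dots,S-1\}\times\mathcal H\times[M].$$
We call $s$ her *shift* and $c$ her *copy index*. Expectations over $b,s,h$ are uniform.

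### 3.3 States and weights

On real functions on $\mathcal H\times[k]$, use the inner product and norm
$$\langle\psi,\psi'\rangle=\mathbb E_h\sum_{a\in[k]}\psi(h,a)\psi'(h,a),\qquad |\psi|=\langle\psi,\psi\rangle^{1/2}.$$

A *state* $p$ specifies a probability distribution $p_{b,s}(h,\cdot)$ on $[k]$ for every $(b,s,h)$. Thus $|p_{b,s}|\le1$. The distance between two states is
$$\operatorname{dist}(p,p')=\mathbb E_{b,s}\,|p_{b,s}-p'_{b,s}|\le\sqrt2 .$$
The *advantage* and the *weight* of a message $g$ at $(b,s)$ are
$$\sigma_{b,s}(g)=\mathbb E_h\big[p_{b,s}(h,h(g))\big]-\frac1k,\qquad w_{b,s}(g)=\sigma_{b,s}(g)^2 .$$
For each coordinate $v$, define a measure on triples $(b,s,g)$ by
$$\nu_v(b,s,g)=P_{vb}\,w_{b,s}(g)/S .$$
It is supported on triples with $v\in I_b$.

### 3.4 The decoder

Given a state $p$, the decoder computes points $z_1,\dots,z_K\in[0,1]^n$ and a *target message* $G^{b,s}=G^{b,s}(p)$ for each $(b,s)$. It works one level at a time.

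Let $A_0$ be the set of all triples $(b,s,g)$. For $j=1,\dots,K$, do the following.

**Read.** For each $v\in[n]$, put
$$m_{j-1}(v)=\nu_v(A_{j-1}),\qquad \pi_j(v)=\sum_{\substack{(b,s,g)\in A_{j-1}\\ v\in I_b}}\nu_v(b,s,g)\,\frac{g_j[b,v]}{R},$$
$$z_j(v)=\frac{\pi_j(v)}{\max\{m_{j-1}(v),\tau\}} .$$
Since $0\le\pi_j(v)\le m_{j-1}(v)$, we have $z_j\in[0,1]^n$.

**Evaluate and round.** Let $y_j=\tilde f(z_j)$. For all $b,s$ and $v\in I_b$, set
$$G^{b,s}_j[b,v]=\lfloor R\,y_j(v)+s/S\rfloor\in\{0,\dots,R\}.$$
Set the unused entries of $G_j^{b,s}$ to $0$.

**Filter.** Let $A_j=\{(b,s,g)\in A_{j-1}:g_j=G_j^{b,s}\}$.

At the end put $m_K(v)=\nu_v(A_K)$. The set $A_K$ consists exactly of the triples $(b,s,G^{b,s})$.

### 3.5 Payoffs

For a pure profile $\mathbf a$ and $c\in[M]$, let $\hat p^{\,c}$ be the empirical state of the copies other than $c$:
$$\hat p^{\,c}_{b,s}(h,a)=\frac{\#\{c'\ne c:\ \mathbf a_{(b,s,h,c')}=a\}}{M-1}.$$
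Player $i=(b,s,h,c)$ receives $1$ if her action equals
$$T_i=h\big(G^{b,s}(\hat p^{\,c})\big),$$
and receives $0$ otherwise. Her own action does not affect $T_i$.

## 4. Proof of Theorem 4

### 4.1 The weights have bounded mass

**Lemma 5.** For any states $p,p'$ with weights $w,w'$, and any $(b,s)$,
$$\sum_g w_{b,s}(g)\le1,\qquad \sum_g|w_{b,s}(g)-w'_{b,s}(g)|\le2\,|p_{b,s}-p'_{b,s}| .$$

*Proof.* Let $\varphi_g(h,a)=\mathbf 1[h(g)=a]-1/k$. Then $\sigma_{b,s}(g)=\langle p_{b,s},\varphi_g\rangle$, and
$$\langle\varphi_g,\varphi_{g'}\rangle=\Pr_h[h(g)=h(g')]-1/k .$$
So the $\varphi_g$ are pairwise orthogonal and have norm at most $1$. Bessel's inequality gives $\sum_g\langle\psi,\varphi_g\rangle^2\le|\psi|^2$ for every $\psi$. Taking $\psi=p_{b,s}$ proves the first claim.

For the second, drop the subscripts. By Cauchy–Schwarz and Bessel,
$$\sum_g|\sigma(g)-\sigma'(g)|\,|\sigma(g)+\sigma'(g)|\le|p-p'|\,|p+p'|\le2|p-p'|.\qquad\square$$

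In particular, $1\ge m_0(v)\ge m_1(v)\ge\dots\ge m_K(v)$ for every $v$.

### 4.2 Surviving weight yields a fixed point

**Lemma 6.** If a state satisfies $\mathbb E_{b,s}\,w_{b,s}(G^{b,s})\ge2\tau$, then $\|z_j-y_j\|\le3\gamma/4$ for some $j\in[K]$.

*Proof.* Put $\mu(b)=\mathbb E_s\,w_{b,s}(G^{b,s})\in[0,1]$. Then $m_K=P\mu$. Since $P$ is doubly stochastic, $m_K$ has mean at least $2\tau$. By (1), its variance is at most $\lambda^2$.

Call $v$ *good* if $m_K(v)\ge\tau$. By Chebyshev's inequality, the fraction of coordinates that are not good is at most $\lambda^2/\tau^2\le\gamma/4$.

Fix a good $v$ and a level $j$. Since $m_{j-1}(v)\ge\tau$, the number $z_j(v)$ is the mean of $g_j[b,v]/R$ under $\nu_v$ conditioned on $A_{j-1}$. On $A_j$, this quantity equals $\lfloor Ry_j(v)+s/S\rfloor/R$, which is within $1/R$ of $y_j(v)$. On $A_{j-1}\setminus A_j$, it is within $1$ of $y_j(v)$. Therefore
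$$|z_j(v)-y_j(v)|\le\frac1R+1-\frac{m_j(v)}{m_{j-1}(v)}\le\frac1R+\ln\frac{m_{j-1}(v)}{m_j(v)} .$$
The logarithms telescope, and $m_0(v)/m_K(v)\le1/\tau$. Hence
$$\frac1K\sum_{j=1}^K|z_j(v)-y_j(v)|\le\frac1R+\frac{\ln(1/\tau)}K\le\frac\gamma2 .$$
For any other coordinate the left side is at most $1$. Averaging over $v$ gives $\frac1K\sum_j\|z_j-y_j\|\le3\gamma/4$. $\square$

### 4.3 The decoder is stable

**Lemma 7.** For any states $p,p'$,
$$\Pr_{b,s}\big[G^{b,s}(p)\ne G^{b,s}(p')\big]\le C^2\big(\operatorname{dist}(p,p')+1/S\big)^{2^{-K}} .$$

*Proof.* Let $\rho=\operatorname{dist}(p,p')$, and mark quantities computed from $p'$ with a prime. Let $\Delta_j$ be the fraction of pairs $(b,s)$ whose two target messages differ somewhere in levels $1,\dots,j$. Thus $\Delta_0=0$. We bound $\Delta_j$ in terms of $\Delta_{j-1}$.

*Reading.* Put
$$\theta_{b,s}=\sum_g\Big|w_{b,s}(g)\,\mathbf 1_{A_{j-1}}(b,s,g)-w'_{b,s}(g)\,\mathbf 1_{A'_{j-1}}(b,s,g)\Big| .$$
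If the two targets at $(b,s)$ agree on levels $1,\dots,j-1$, the two indicators coincide. Lemma 5 then gives $\theta_{b,s}\le2|p_{b,s}-p'_{b,s}|$. Otherwise it gives $\theta_{b,s}\le2$. So
$$\mathbb E_{b,s}\,\theta_{b,s}\le2(\rho+\Delta_{j-1}).$$

Both $|m_{j-1}(v)-m'_{j-1}(v)|$ and $|\pi_j(v)-\pi'_j(v)|$ are at most $\sum_bP_{vb}\,\mathbb E_s\theta_{b,s}$. Since $P$ is doubly stochastic, averaging over $v$ gives
$$\|m_{j-1}-m'_{j-1}\|\le2(\rho+\Delta_{j-1}),\qquad \|\pi_j-\pi_j'\|\le2(\rho+\Delta_{j-1}).$$
For real numbers $B,B'\ge\tau$ and $0\le\pi'\le B'$, we have
$$\Big|\frac\pi B-\frac{\pi'}{B'}\Big|\le\frac{|\pi-\pi'|}{B}+\frac{\pi'}{B'}\cdot\frac{|B-B'|}{B}\le\frac{|\pi-\pi'|+|B-B'|}{\tau}.$$
The map $m\mapsto\max\{m,\tau\}$ is $1$-Lipschitz, so $\|z_j-z_j'\|\le4(\rho+\Delta_{j-1})/\tau$.

*Evaluating.* The regularity of $f$ and the accuracy of $\tilde f$ now give
$$\|y_j-y_j'\|\le\frac{2\Lambda}{\sqrt\tau}\sqrt{\rho+\Delta_{j-1}}+\frac2{RS}. \tag{3}$$

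*Rounding.* Hermite's identity states that $\sum_{s=0}^{S-1}\lfloor t+s/S\rfloor=\lfloor St\rfloor$. So for $t\ge t'$, at most $\lfloor St\rfloor-\lfloor St'\rfloor\le S(t-t')+1$ shifts round $t$ and $t'$ differently.

Apply this to $Ry_j(v)$ and $Ry'_j(v)$, and take a union bound over $v\in I_b$. Each $v$ lies in at most $D$ blocks, so
$$\Delta_j\le\Delta_{j-1}+D\big(R\,\|y_j-y'_j\|+1/S\big). \tag{4}$$

*The recursion.* Let $\beta_j=\rho+1/S+\Delta_j$. Then $\beta_j\le4$, and so $\beta_j\le2\sqrt{\beta_j}$. By (3) and (4),
$$\beta_j\le(1+3D)\beta_{j-1}+\frac{2DR\Lambda}{\sqrt\tau}\sqrt{\beta_{j-1}}\le C\sqrt{\beta_{j-1}} .$$
Since $C\ge1$, iterating gives $\Delta_K\le\beta_K\le C^2\beta_0^{\,2^{-K}}$. $\square$

### 4.4 Low regret forces surviving weight

The *mean state* of a mixed profile $x$ is
$$p_{b,s}(h,a)=\frac1M\sum_{c=1}^M x_{(b,s,h,c)}(a).$$

**Lemma 8.** If $x$ has average regret at most $\varepsilon$, its mean state satisfies $\mathbb E_{b,s}\,w_{b,s}(G^{b,s})\ge2\tau$.

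*Proof.* Draw a pure profile $\mathbf a\sim x$. Fix $c$ and let $\bar p=\mathbb E_{\mathbf a}\,\hat p^{\,c}$.

For each $(b,s,h)$, the vector $\hat p^{\,c}_{b,s}(h,\cdot)$ is the average of $M-1$ independent random standard basis vectors. Hence
$$\mathbb E_{\mathbf a}|\hat p^{\,c}_{b,s}-\bar p_{b,s}|^2\le\frac1{M-1}.$$
Also, $p$ is a convex combination of $\bar p$ and another state, with coefficient $1/M$ on the latter. So $|\bar p_{b,s}-p_{b,s}|\le\sqrt2/M$. Together these give
$$\mathbb E_{\mathbf a}\operatorname{dist}(\hat p^{\,c},p)\le\frac1{\sqrt{M-1}}+\frac{\sqrt2}M\le\frac3S .$$
By Lemma 7, Jensen's inequality and (2),
$$\Pr_{\mathbf a,b,s}\big[G^{b,s}(\hat p^{\,c})\ne G^{b,s}(p)\big]\le C^2(4/S)^{2^{-K}}\le\eta/4. \tag{5}$$

For a player $i=(b,s,h,c)$, let $a_i^*=h(G^{b,s}(p))$ and $e_i=\Pr_{\mathbf a}[T_i\ne a_i^*]$. Inequality (5) holds for every $c$, so the average of $e_i$ over all players is at most $\eta/4$.

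Deviating to $a_i^*$ earns player $i$ exactly $1-e_i$. Her payoff under $x$ is at most $x_i(a_i^*)+e_i$. Her regret is therefore at least $1-x_i(a_i^*)-2e_i$.

By the definition of the advantage, the average of $x_i(a_i^*)$ over all players is $1/k+\mathbb E_{b,s}\,\sigma_{b,s}(G^{b,s})$. Thus
$$\varepsilon\ge1-\frac1k-\mathbb E_{b,s}\,\sigma_{b,s}(G^{b,s})-\frac\eta2 .$$
This says that $\mathbb E_{b,s}\,\sigma_{b,s}(G^{b,s})\ge\eta/2$. By Jensen's inequality, $\mathbb E_{b,s}\,w_{b,s}(G^{b,s})\ge\eta^2/4=2\tau$. $\square$

### 4.5 Completing the proof

Take $Q=\max\{SM|\mathcal H|,\ RS,\ MK\}$. The game has $SM|\mathcal H|\,n$ players.

**Item 1.** Run the decoder on the mean state and output the $z_j$ that minimizes $\|z_j-y_j\|$. By Lemmas 8 and 6,
$$\|z_j-f(z_j)\|\le3\gamma/4+1/(RS)\le\gamma .$$
The decoder makes $K$ evaluations of $\tilde f$. Apart from these, it performs a constant number of rational operations and roundings per coordinate.

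**Item 2.** Run the decoder on the $M$ states $\hat p^{\,c}$.

**Item 3.** Form a graph on $[n]$ by joining $u$ and $v$ if $P_{uv}>0$, or if either coordinate is an input to the other under $\tilde f$. Its maximum degree is at most $D+2q$.

The level $G_j^{b,s}$ is determined by the values $y_j(v)$ with $v\in I_b$. Each $y_j(v)$ is determined by values $z_j(u)$ with $u$ within distance $1$ of $v$. Each $z_j(u)$ is determined by the weights and the first $j-1$ target levels at blocks within distance $1$ of $u$.

By induction on $j$, the first $j$ levels of $G^{b,s}$ depend only on the state at blocks within distance $3j$ of $b$. Join two players if their blocks are within distance $3K$. This represents the game as a graphical game of degree at most $SM|\mathcal H|\,(D+2q+1)^{3K}$. $\blacksquare$

## 5. Consequences

### 5.1 Graphical games

A Pure-Circuit instance has nodes $[n]$ and a set of gates, each on three distinct nodes. Every node is the output of exactly one gate and an input of exactly one gate. For an assignment $\chi:[n]\to\{0,1,\bot\}$, the gates impose these conditions.

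- **NAND**, with inputs $u,v$ and output $w$. If $\chi(u)=\chi(v)=1$, then $\chi(w)=0$. If $\chi(u)=0$ or $\chi(v)=0$, then $\chi(w)=1$.
- **PURIFY**, with input $u$ and outputs $v,w$. At least one of $\chi(v),\chi(w)$ lies in $\{0,1\}$. If $\chi(u)\in\{0,1\}$, then $\chi(v)=\chi(w)=\chi(u)$.

The problem *$\delta$-Pure-Circuit* asks for an assignment that satisfies at least a $1-\delta$ fraction of the gates. By [DFHM26, Theorem 2.2], its PPAD-hardness for some $\delta>0$ is equivalent to the generalized-circuit form of PCP for PPAD.

**Proof of Theorem 1.** Assume $\delta\le1$. Let $r_a(t)=\min\{1,\max\{0,5(t-a)\}\}$. This function is $0$ for $t\le a$ and $1$ for $t\ge a+1/5$. Define $f$ gate by gate:
$$\text{NAND:}\quad f_w(z)=1-r_{2/5}\big(\min\{z(u),z(v)\}\big),$$
$$\text{PURIFY:}\quad f_v(z)=r_{1/5}(z(u)),\qquad f_w(z)=r_{3/5}(z(u)).$$
The map $f$ is $2$-local and satisfies $\|f(z)-f(z')\|\le10\|z-z'\|$. Since $\|z-z'\|\le1$, it is $10$-regular.

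Apply Theorem 4 with $\tilde f=f$ and $\gamma=\delta/10$. The game has constant degree, so its payoff tables can be written down in polynomial time. Any profile of average regret at most $\varepsilon$ yields a point $z$ with $\|f(z)-z\|\le\gamma$.

Set $\chi(v)=0$ if $z(v)\le1/5$, set $\chi(v)=1$ if $z(v)\ge4/5$, and set $\chi(v)=\bot$ otherwise. Call $v$ *accurate* if $|z(v)-f_v(z)|\le1/5$. If $v$ is accurate and $f_v(z)\in\{0,1\}$, then $\chi(v)=f_v(z)$.

Every gate whose outputs are accurate is satisfied:

- For NAND, $f_w=0$ if both inputs are at least $4/5$, and $f_w=1$ if either input is at most $1/5$.
- For PURIFY, $f_v=f_w=0$ if $z(u)\le1/5$, and $f_v=f_w=1$ if $z(u)\ge4/5$. Moreover, $f_v=1$ if $z(u)\ge2/5$, and $f_w=0$ otherwise.

By Markov's inequality, at most $5\gamma n=\delta n/2$ nodes are inaccurate. There are at least $n/2$ gates, so at most a $\delta$ fraction of them is violated. This proves (a).

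For (b), hardness follows from (a). Finding an $\varepsilon$-NE in a bounded-degree graphical game is in PPAD [DGP09], and every $\varepsilon$-NE has average regret at most $\varepsilon$. $\blacksquare$

### 5.2 Succinct games and queries

Let $\|z\|_2=(\frac1n\sum_v z(v)^2)^{1/2}$. We use Rubinstein's hardness result for Euclidean fixed points [Rub16, Theorem 3.2 and Section 4 of the arXiv version]; see also [BR17]. It does not depend on PCP for PPAD.

> There is a constant $c_0\in(0,1)$ for which the following problem is hard: given $f:[0,1]^n\to[0,1]^n$ that is $(1/c_0)$-Lipschitz in $\|\cdot\|_2$, find $z$ with $\|f(z)-z\|_2\le c_0$.
>
> (i) It is PPAD-hard for succinctly described maps that can be evaluated to any fixed precision in polynomial time.
>
> (ii) With oracle access to $f$, randomized algorithms with success probability $2/3$ need $2^{\Omega(n)}$ evaluations, for infinitely many $n$.

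Part (ii) is the black-box form of the same reduction. It underlies the query lower bound in [Rub16].

**Proof of Theorem 2.** Every $z\in[-1,1]^n$ satisfies $\|z\|\le\|z\|_2\le\|z\|^{1/2}$. So the maps above are $(1/c_0)$-regular, and $\|f(z)-z\|\le c_0^2$ implies $\|f(z)-z\|_2\le c_0$. Apply Theorem 4 with $\Lambda=1/c_0$ and $\gamma=c_0^2$.

For (a), let $\tilde f$ be a deterministic polynomial-time evaluation of $f$ to precision $1/Q$, clipped to the cube. Item 2 gives a polynomial-size payoff circuit, constructible in polynomial time. Item 1 recovers a solution.

For (b), let $\tilde f=f$. An algorithm that makes $T$ payoff queries yields a fixed-point algorithm with the same success probability and at most $Q(T+1)$ evaluations. Hence $T\ge2^{\Omega(n)}$. Since $n\le N\le Qn$, this is $2^{\Omega(N)}$. $\blacksquare$

### 5.3 Satisfying a fraction of the players

**Proof of Corollary 3.** (a) Such a profile has average regret at most $\alpha\varepsilon+(1-\alpha)=1-\alpha(1-\varepsilon)$. This is a constant below $1-1/k$.

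(b) Let each player independently choose a uniformly random $t$-element subset of $[k]$ and mix uniformly over it. The least-indexed best response of player $i$ is determined by the other players' subsets. It therefore lies in her own subset with probability $t/k$. When it does, her regret is at most $1-1/t$.

In a game of degree $d$, each of these events depends on at most $d+1$ choices. The method of conditional expectations therefore finds, in polynomial time, subsets for which at least a $t/k$ fraction of the events occur. $\blacksquare$

### 5.4 PCP for PPAD is necessary for average regret

The generalized-circuit form of PCP for PPAD says that, for some $\varepsilon',\delta'>0$, it is PPAD-hard to satisfy a $1-\delta'$ fraction of the gates of a generalized circuit to within $\varepsilon'$. Such a circuit may have cycles, and its values lie in $[0,1]$. Its gates include constants, copying, and addition and subtraction truncated to $[0,1]$.

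**Proposition 9.** Suppose that for some constants $k,d$ and $\varepsilon\in(0,1)$, finding a profile of average regret at most $\varepsilon$ in $k$-action graphical games of degree $d$ is PPAD-hard. Then PCP for PPAD holds.

*Proof.* Fix a rational $0<\kappa\le\varepsilon/(4k+2)$. Given variables $\xi_{ia}\in[0,1]$, let $x_i(a)$ be proportional to $\xi_{ia}+\kappa$. Define
$$\Phi_{ia}(\xi)=\max\Big\{0,\ 1-\frac{\max_{a'}u_i(a',x_{-i})-u_i(a,x_{-i})}{\kappa}\Big\}.$$

Suppose $|\xi_{ia}-\Phi_{ia}(\xi)|\le\kappa$ for all actions $a$ of player $i$. A best response then has $\xi_{ia}+\kappa\ge1$. So each action that loses at least $\kappa$ has probability at most $2\kappa$. The regret of $i$ is therefore at most $\kappa+2k\kappa\le\varepsilon/2$.

Each $\Phi_{ia}$ depends on at most $kd$ variables. It is $L$-Lipschitz in their maximum norm, for an integer $L=L(k,d,\kappa)$. It is thus within $\kappa/2$ of
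$$\max_\zeta\ \max\{0,\ \Phi_{ia}(\zeta)-L\|\xi-\zeta\|_\infty\},$$
where $\zeta$ ranges over a rational grid of mesh at most $\kappa/(4L)$ in those variables.

Maxima, absolute differences and truncated integer multiples can be built from the listed gates. So this expression has an acyclic circuit of size at most a constant $B$. Make $\xi_{ia}$ its output node. For a small enough constant $\varepsilon'$, satisfying all its gates to within $\varepsilon'$ gives $|\xi_{ia}-\Phi_{ia}(\xi)|\le\kappa$.

For $N$ players there are at most $kBN$ gates. With $\delta'=\varepsilon/(2kB)$, at most $\varepsilon N/2$ players have a violated gate in one of their circuits. The average regret is then at most $\varepsilon$. $\blacksquare$

## 6. What remains open

Proposition 9 concerns average regret. It is open whether the hardness of ordinary $\varepsilon$-NE in graphical games, for $1/2\le\varepsilon<1-1/k$, can be proved without PCP for PPAD. The degree in Theorem 1 is a very large constant, and the threshold for a given small degree is unknown. Our games are not polymatrix games, so the threshold for that class is not addressed here.

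## References

- [Bab16] Y. Babichenko. Query complexity of approximate Nash equilibria. *J. ACM*, 2016.
- [BPR16] Y. Babichenko, C. Papadimitriou, A. Rubinstein. Can almost everybody be almost happy? *ITCS*, 2016.
- [BR17] Y. Babichenko, A. Rubinstein. Communication complexity of approximate Nash equilibria. *STOC*, 2017.
- [CCT17] X. Chen, Y. Cheng, B. Tang. Well-supported versus approximate Nash equilibria: query complexity of large games. *ITCS*, 2017.
- [CDT09] X. Chen, X. Deng, S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. *J. ACM*, 2009.
- [DFHM24] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Pure-Circuit: tight inapproximability for PPAD. *J. ACM*, 2024. arXiv:2209.15149.
- [DFHM26] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Fisher markets with approximately optimal bundles and the need for a PCP theorem for PPAD. arXiv:2604.27276, 2026.
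- [DFSS17] A. Deligkas, J. Fearnley, R. Savani, P. Spirakis. Computing approximate Nash equilibria in polymatrix games. *Algorithmica*, 2017.
- [DGP09] C. Daskalakis, P. Goldberg, C. Papadimitriou. The complexity of computing a Nash equilibrium. *SIAM J. Comput.*, 2009.
- [Din07] I. Dinur. The PCP theorem by gap amplification. *J. ACM*, 2007.
- [DLWZ26] X. Deng, N. Li, Z. Wang, J. Zhang. Hardness amplification for approximate Nash equilibrium with constantly many players. arXiv:2610.25608, 2026.
- [GK21] P. Goldberg, M. Katzman. Lower bounds for the query complexity of equilibria in Lipschitz games. arXiv:2107.03898, 2021.
- [Hås01] J. Håstad. Some optimal inapproximability results. *J. ACM*, 2001.
- [Liu26] Z. Liu. Tight inapproximability of pacing and throttling equilibria in second-price auctions. arXiv, August 2026.
- [LMM03] R. Lipton, E. Markakis, A. Mehta. Playing large games using simple strategies. *EC*, 2003.
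- [OAI26] OpenAI. Preprint announcing a proof of the PCP-for-PPAD conjecture with a quasilinear reduction, 2026. Cited as reported in [DLWZ26].
- [Rub16] A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. *FOCS*, 2016. arXiv:1606.04550.
- [Rub18] A. Rubinstein. Inapproximability of Nash equilibrium. *SIAM J. Comput.*, 2018.
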